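# Near neighbors under edit distance without exponential dependence on the radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** McCauley's data structure finds a $c$-approximate $r$-near neighbor among $n$ strings of length $d$ in time $\tilde O(d\,3^r n^{1/c})$. For every fixed $\varepsilon>0$, we achieve query time $d\,n^{\varepsilon}\,\mathrm{poly}(r,\log nd)$ with approximation $O(\log(2+r/\log n))$, in space about $n^{1+\varepsilon}$. The approximation is constant for $r=O(\log n)$, is $O(\log 2r)$ for every radius, and does not depend on $d$. The best previous approximation for general radii was $\mathrm{poly}(\log d)$. We also improve the factor $3^r$ for every $c$.

## 1. Introduction

We are given a set $S$ of $n$ strings of length at most $d$, and an integer $1\le r\le d$. In the **$(c,r)$-near neighbor problem**, a query is a string $q$ of length at most $d$. If some $x\in S$ has $\mathrm{ED}(q,x)\le r$, we must return, with probability at least $2/3$, some $y\in S$ with $\mathrm{ED}(q,y)\le cr$.

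### Previous results

- McCauley [M21] obtains query time $\tilde O(d\,3^rn^{1/c})$ and space $\tilde O(3^rn^{1+1/c}+dn)$, assuming $d=O(n)$. This is no better than a scan once $r\ge\log_3 n$. Function inversion [M24] reduces the space at the expense of query time.
- Cole, Gottlieb and Lewenstein [CGL04] solve the exact problem with overhead $2^{O(r)}\binom{r+\log n}{r}$, also exponential in $r$.
- Indyk [I04] obtains constant approximation with space $n^{d^{\gamma}}$, for any constant $\gamma>0$.
- With query time $\mathrm{poly}(d)\,n^\varepsilon$ and polynomial space, embeddings give approximation $O(r)$ [CGK16] and $2^{O(\sqrt{\log d\log\log d})}$ [OR07]. Andoni and Nosatzki [AN25] improved the latter to $\mathrm{poly}(\log d)$. This is the best general bound I know of. I quote it in its announced form and have not checked the exponent of the logarithm.

### New results

Logarithms are to base 2, and $Z=r\lceil\log(nd)\rceil$.

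**Theorem 1.** There is an absolute constant $C_0$ such that, for every $\varepsilon\in(0,1)$, the $(c,r)$-near neighbor problem has the following solutions.

**(a)** If
$$c\ \ge\ \frac{C_0}{\varepsilon}\,\log\Big(2+\frac{r}{\varepsilon^2\log n}\Big),$$
the query time is $Z^{O(1/\varepsilon)}d\,n^\varepsilon$, the space is $O(dn)+Z^{O(1/\varepsilon)}(n+d)n^{\varepsilon}$, and the preprocessing time is $Z^{O(1/\varepsilon)}d\,n^{1+\varepsilon}$.

**(b)** If $c\ge (C_0/\varepsilon)\log(2r)$, the query time is $dY$, the space is $O(dn)+Y(n^{1+\varepsilon}+d)$, and the preprocessing time is $Yd\,n^{1+\varepsilon}$. Here $Y=Z^{O(1)}2^{O(\sqrt{\log n\log Z})}$, which is $n^{o(1)}$ whenever $Z=n^{o(1)}$.

For fixed $\varepsilon$, part (a) gives:

| Radius | Approximation | Query time |
|---|---|---|
| $O(\log n)$ | $O(1)$ | $\tilde O(dn^\varepsilon)$ |
| $\mathrm{polylog}\,n$ | $O(\log\log n)$ | $\tilde O(dn^\varepsilon)$ |
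| any $r$ | $O(\log 2r)$ | $\tilde O(dn^\varepsilon)\,\mathrm{poly}(r)$ |

Part (a) can also be put in McCauley's form. Fix $\varepsilon$ and let $c\ge 2C_0/\varepsilon$. Pad $S$ with copies to size $n'$, where $\log n'=\max\{\log n,\lceil 4r2^{-\varepsilon c/C_0}/\varepsilon^2\rceil\}$. The hypothesis of (a) then holds for every $r$, and the query time is
$$Z^{O(1)}\,d\,n^{\varepsilon}\,b^{\,r},\qquad b=1+2^{-\Omega(c)}\ \text{ as } c\to\infty .$$
So the base 3 is replaced by a base that tends to 1 exponentially fast in $c$.

In Theorem 1(a), the degree of the polynomial in $r$ depends on $\varepsilon$. The next theorem avoids this.

**Theorem 2.** For every $\varepsilon\in(0,1)$ and every $r$, approximation $O(\varepsilon^{-1}\log d)$ is achievable with query time $O_\varepsilon(d^{O(1)}n^\varepsilon)$, and with space and preprocessing time $O_\varepsilon(d^{O(1)}n^{1+\varepsilon})$. The exponents of $d$ are absolute constants.

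The last theorem covers small $c$ as well.

**Theorem 3.** For all $c\ge1$ and all $r$, query time $\tilde O(cr\,d\,Q)$ and space $O((n+d)Q+dn)$ are achievable, where
$$Q=n^{1/c}\cdot\min\Big\{\big(3-n^{-1/(cr)}\big)^r,\ \exp\sqrt{3r\ln n/c}\Big\}<3^rn^{1/c}.$$

McCauley's bound is useful only for $r\le\log n$, and gains only a constant factor from taking $c>\log n$. So in comparing the two, the factor $cr$ is absorbed in $\tilde O$.

We do not obtain constant approximation with polynomial space for all radii.

### The idea, and credits

For a set $P$ of strings we build a small dictionary that is *saturated*. This means that any concatenation of two dictionary words approximates a substring better than the whole dictionary does for only a small fraction of $P$.

Suppose two adjacent pieces of the query are close to the dictionary but their union is not. Then the concatenation of their two dictionary words selects a small subset of $P$ that contains the near neighbor, and we recurse on that subset. If this never happens, the whole query is close to one dictionary word, whose answer is precomputed. The errors *add* over the levels of merging, which gives a logarithmic factor.

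We use several known ideas: locality-sensitive and data-dependent hashing [IM98, AR15], replacing pieces of a query by representatives [I04], and randomly shifted centers [MPX13]. The hash in Section 2 is McCauley's, which builds on [CGK16]; only its analysis is new. Section 5 uses sliding windows [OR07], exponential weights [MT07] and MinHash [B97, MJ18]. Weighted Jaccard similarity as the target of a data-dependent map is due to [AN25].

### Conventions

We assume $n,d\ge2$ and that a letter fits in a machine word. Running times are expected. Real numbers occur only as probabilities and sampling weights, and we treat them as exact. For strings of length $O(d)$, the value $\min(\mathrm{ED},t)$ can be computed in time $O(dt)$ [U85].

In Sections 4 and 5, all strings have length exactly $d$, a power of two. To arrange this, pad with a new letter. The padded strings satisfy $\mathrm{ED}(x,y)\le \mathrm{ED}(x',y')\le2\,\mathrm{ED}(x,y)$, so $c$, $r$ and $d$ change by factors of at most 2. We write $y[a,b)$ for the substring at positions $a,\dots,b-1$.

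## 2. A sharper analysis of McCauley's hash

**Lemma 1.** Let $\phi,\eta\in(0,1)$ and $\theta=3/(\phi^{-1}+1+\phi)$. There is a random function $h$ on strings of length at most $d$, with description size and evaluation time $O(d+\log(1/\eta))$, such that
$$\phi^{\mathrm{ED}(x,y)}\le\Pr[h(x)=h(y)]\le\theta^{\mathrm{ED}(x,y)}+\eta .$$

*Proof.* Define $\alpha>0$ by $\alpha^2(1+3/\theta)=1$. Since $\theta<1$, we have $\alpha<1/2$. The *head* of a string is its first letter, or a special end symbol if the string is empty. Let $u'$ be $u$ without its first letter, with $u'=u$ if $u$ is empty.

The hash runs for $T$ steps. In each step, independently of other steps, it assigns pairwise independent actions to the symbols, which takes $O(1)$ words to describe. It then applies the action assigned to the current head:

- with probability $\alpha$, output $\bot$;
- with probability $\alpha$, output $\bot$ and remove the head;
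- with probability $1-2\alpha$, output the head and remove it.

Run the hash on $x$ and $y$. Let $e_t$ be the edit distance between the remaining suffixes after $t$ steps. Let $\chi_t$ be the indicator that the outputs agree so far. We claim that $\chi_t\phi^{e_t}$ is a submartingale and $\chi_t\theta^{e_t}$ is a supermartingale.

Suppose $\chi_t=1$. Let $u,v$ be the remaining suffixes and put $e=e_t$. If their heads agree, the outputs agree and the distance is unchanged.

If the heads differ, the outputs agree in exactly four cases, each of probability $\alpha^2$. The resulting distances are
$$e,\qquad f_1=\mathrm{ED}(u',v),\qquad f_2=\mathrm{ED}(u,v'),\qquad f_3=\mathrm{ED}(u',v').$$
The edit distance recurrence gives $\min_i f_i=e-1$, also when one suffix is empty. Moreover, $f_3$ is within 1 of both $f_1$ and $f_2$. So in sorted order the $f_i$ are at most $e-1$, $e$ and $e+1$. Hence
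$$\alpha^2\Big(\phi^e+\sum_i\phi^{f_i}\Big)\ge\alpha^2\phi^e(1+\phi^{-1}+1+\phi)=\phi^e,$$
$$\alpha^2\Big(\theta^e+\sum_i\theta^{f_i}\Big)\le\alpha^2\theta^e(1+3/\theta)=\theta^e .$$
This proves the claim.

It follows that $\Pr[\chi_T=1]\ge\phi^{e_0}$ and $\Pr[\chi_T=1,\ e_T=0]\le\theta^{e_0}$. Finally, $e_T>0$ only if one of the strings is not exhausted. Each step removes the head with probability at least $1/2$, independently. By a Chernoff bound, $\Pr[e_T>0]\le\eta$ for some $T=O(d+\log(1/\eta))$. ∎

**Proof of Theorem 3.** Put $\lambda=n^{1/(cr)}$ and define $\beta>0$ by $1+2\cosh\beta=3\lambda$. Apply Lemma 1 with $\phi=\exp(-\beta)$ and $\eta=1/n$, so that $\theta=1/\lambda$. Pairs within distance $r$ collide with probability at least $\exp(-\beta r)$. Pairs at distance more than $cr$ collide with probability at most $2/n$.

Build $\lceil2\exp(\beta r)\rceil$ independent tables. Each is an array of pointers sorted by hash value, and values are recomputed during binary search. The query tests colliding strings until it finds one within distance $cr$. It succeeds with probability at least $1-\exp(-2)$, and it tests at most two far strings per table in expectation.

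It remains to show $\exp(\beta r)\le Q$. The first bound follows from $\exp(\beta)<3\lambda-1$. For the second, put $a=\ln\lambda$ and $b=a+\sqrt{3a}$. If $a\le1$, then
$$(1+2\cosh b)/3\ \ge\ 1+b^2/3\ \ge\ 1+a+a^2\ \ge\ \lambda .$$
If $a>1$, then $(1+2\cosh b)/3\ge\exp(b)/3\ge\lambda$. In both cases $\beta\le b$, and $\exp(br)=n^{1/c}\exp\sqrt{3r\ln n/c}$. ∎

## 3. Saturated dictionaries

Let $\partial=\min(\mathrm{ED},\Lambda)$, where $\Lambda$ is a positive integer or $\infty$. This is a metric, and
$$\partial(u_1u_2,v_1v_2)\le\partial(u_1,v_1)+\partial(u_2,v_2).\tag{1}$$

Let $P$ be a set of $N$ strings. Suppose each $y\in P$ comes with a set $F(y)$ of at most $A$ of its substrings. A *dictionary* is a finite set $D$ of words that contains the empty word. Put
$$\delta(u)=\min_{w\in D}\partial(w,u).$$
Then $\delta$ is 1-Lipschitz and $\delta(u)\le\min(\Lambda,|u|)$.

Let $U$ be the list of the $|D|^2$ concatenations of two words of $D$. A word $w$ *helps* $y$ if $\partial(w,u)<\delta(u)$ for some $u\in F(y)$. Given $B\ge2$, we call $D$ *saturated* if every $w\in U$ helps at most $N/B$ strings of $P$.

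**Lemma 2.** Any dictionary can be made saturated by adding at most $AB\min(\Lambda,d)$ words. Each added word has length less than $2d$ and is a concatenation of two earlier words.

*Proof.* While some $w\in U$ helps more than $N/B$ strings, add it to $D$ and update $\delta$ and $U$. The nonnegative integer $\sum_{y\in P}\sum_{u\in F(y)}\delta(u)$ starts at no more than $NA\min(\Lambda,d)$, and it drops by more than $N/B$ in each round. An added word satisfies $\mathrm{ED}(w,u)<|u|\le d$ for some $u$, so $|w|<2d$. ∎

For every $w\in D$ we store a string $y_w\in P$ that is $\partial$-nearest to $w$. The *dictionary candidate* for a query $q$ is $y_w$, where $w$ is a word of $D$ nearest to $q$. If $x\in P$ and $\mathrm{ED}(q,x)\le r$, then
$$\partial(q,y_w)\le\delta(q)+\partial(w,x)\le2\delta(q)+r.\tag{2}$$

## 4. Proof of Theorem 1

For the analysis, fix a query $q$ and a string $x\in S$ with $\mathrm{ED}(q,x)\le r$.

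### 4.1 Restricting to few substrings

This step keeps the running time linear in $d$.

Apply Lemma 1 with $\phi=\exp(-1/(20r))$ and $\eta=1/(40n^2)$. Then $1/\theta\ge1+1/(1200r^2)$. Hence $\theta^R\le\eta$ for some integer $R$ with $r\le R=O(r^2\log n)$. Partition $S$ into buckets using one such hash function.

The strings $q$ and $x$ collide with probability at least $0.95$. By a union bound, with probability at least $0.95$ no two strings of $S\cup\{q\}$ at distance more than $R$ collide. We condition on both events.

In each bucket choose a string $z$, and discard any string farther than $R$ from it. The query goes to its own bucket and gives up if $\mathrm{ED}(q,z)>R$. Under our conditioning, $x$ is kept and the query does not give up.

From now on we work in one bucket and set $\Lambda=2R$. Then $\partial(q,y)=\mathrm{ED}(q,y)$ for every $y$ in the bucket.

For a dyadic interval $I=[a,b)\subseteq[0,d)$, let $I^+=[a-r,b+r)\cap[0,d)$. Call $I$ *quiet* for $y$ if $y[I^+]=z[I^++s]$ for some $|s|\le R$ with $I^++s\subseteq[0,d)$. Otherwise call $I$ *active* for $y$. Dyadic subintervals of a quiet interval are quiet. Define:

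- the *cuts* $C(y)$: the points $0$ and $d$, and the midpoints of all active dyadic intervals of length at least 2;
- the *fragments* $F(y)$: all substrings $y[a,b)$ with both $a$ and $b$ within distance $r$ of $C(y)$.

**Lemma 3.** If $\mathrm{ED}(y,z)\le R$, then $|C(y)|\le2+(2r+1)R\log d$.

*Proof.* Take an optimal alignment of $y$ to $z$. Mark each deleted or substituted position of $y$. For each insertion, mark the preceding position of $y$, if there is one. There are at most $R$ marks, and $I$ is quiet if $I^+$ contains no mark. A position lies in $I^+$ for at most $2r+1$ dyadic intervals $I$ of each length. ∎

Fix an integer $A=Z^{O(1)}$ that bounds $Z$, $R$, $|C(y)|$ and $|F(y)|$ for all such $y$. Cuts and fragments can be computed directly in time $dA^{O(1)}$.

### 4.2 The data structure

The parameters are $\gamma\in(0,1)$, an integer $B\ge A$, and
$$k\in\{0,\lceil\gamma\log B\rceil\}\quad\text{with } k\le r .$$
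Put $G=\lceil B^\gamma\rceil$, $\ell=\lceil\ln(20A^2n)\rceil$ and $L=2^{k+1}\ell$.

We need a random function $h$ and a threshold $K$ such that
$$\Pr[h(u)=h(v)]\ \begin{cases}\ge2^{-k}&\text{if }\mathrm{ED}(u,v)\le k,\\[2pt] \le 2^{-k}/(4AB)&\text{if }\mathrm{ED}(u,v)>K.\end{cases}\tag{3}$$
For $k=0$, take the identity and $K=0$. Otherwise apply Lemma 1 with $\phi=1/2$, $\theta=6/7$ and $\eta=2^{-k}/(8AB)$, which gives $K=O(\log B)$.

The structure is a tree whose nodes hold subsets of the bucket. The root holds the whole bucket. For each depth, draw fresh independent functions $h_1,\dots,h_L$ satisfying (3). A node with at most $B$ strings is a leaf. A node holding a set $P$ of $N>B$ strings is built as follows.

**Dictionary.** Call a position *popular* if it lies in $C(y)$ for more than $N/B$ strings $y\in P$. There are at most $AB$ popular positions. Initialize $D$ with:

- the empty word;
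- all substrings of $z$ whose two endpoints are each within $R+r$ of a popular position;
- all fragments of $2B\ell$ independent uniform samples from $P$.

Saturate $D$ using Lemma 2. Since $R\le A\le B$ and $\ell=O(A)$, we get $|U|=|D|^2\le B^{O(1)}$. Store the strings $y_w$.

**Shifts.** Let $\kappa$ be the least integer with $G^\kappa\ge4|U|$, so $\kappa=O(1/\gamma)$. Give each $w\in U$ an independent integer $\xi_w\ge0$ with $\Pr[\xi_w\ge j]=G^{-j}$. For $s\in\{1,\dots,r\}$ define
$$\mathrm{score}_s(w,u)=\partial(w,u)-2s\,\xi_w .$$
Let $W_s(u)$ be the set of $w\in U$ whose score is within $2s$ of the minimum.

We claim that $\mathbb E|W_s(u)|\le G^2$. Fix all shifts except $\xi_w$. There is a threshold $b$ such that $w$ is the unique minimizer exactly when $\xi_w>b$, and $w\in W_s(u)$ exactly when $\xi_w\ge b-1$. The second event is at most $G^2$ times as likely as the first. Summing over $w$ proves the claim.

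By a union bound and Markov's inequality, with probability at least $1/2$ we have both
$$\max_w\xi_w\le\kappa-1\qquad\text{and}\qquad\sum_{y\in P}\sum_{u\in F(y)}\sum_{s=1}^r|W_s(u)|\le4NArG^2.\tag{4}$$
Resample the shifts until (4) holds.

**Keys.** A string $y\in P$ has three types of keys:

1. every position in $C(y)$;
2. every pair $(t,h_t(u))$ with $t\le L$ and $u\in F(y)$;
3. every $w\in U$ such that, for some $u\in F(y)$ and some $s$, we have $w\in W_s(u)$ and $\partial(w,u)<\delta(u)$.

A key is *light* if at most $N/B$ strings of $P$ have it. By saturation, **every key of type 3 is light**. For each light key that occurs, create a child holding the strings with that key.

**Query.** At a leaf, all strings are candidates. At an internal node, the query records the dictionary candidate and computes its own keys. Types 1 and 2 are defined as above. For type 3, it takes one minimizer of $\mathrm{score}_s(\cdot,v)$ for each $v\in F(q)$ and each $s\le r$. It then visits every child labelled by one of its keys. At the end it returns the closest candidate.

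### 4.3 Correctness

An optimal alignment of $q$ and $x$ gives a nondecreasing map $\sigma$ on $\{0,\dots,d\}$, with $\sigma(0)=0$ and $\sigma(d)=d$, such that the numbers
$$e_i=\mathrm{ED}\big(q[i,i+1),\,x[\sigma(i),\sigma(i+1))\big)$$
sum to at most $r$. In particular $|\sigma(i)-i|\le r$. For $I=[a,b)$ write
$$q_I=q[a,b),\qquad x_I=x[\sigma(a),\sigma(b)),\qquad e(I)=\sum_{i\in I}e_i .$$
We call $e(I)$ the *weight* of $I$. It satisfies $\mathrm{ED}(q_I,x_I)\le e(I)$.

Call $I$ *common* if both its endpoints lie in $C(q)\cap C(x)$. In that case $q_I\in F(q)$ and $x_I\in F(x)$. The *atoms* are the intervals between consecutive points of $C(q)\cap C(x)$.

In Lemmas 4–7, fix an internal node whose set $P$ contains $x$.

**Lemma 4 (few edits).** With probability at least $1-1/(20n)$ over the node's samples and hash functions, one of the following holds:

- $q$ and $x$ share a light key;
- $\delta(q_I)\le K+k$ for every common $I$ with $e(I)\le k$.

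*Proof.* Fix such an $I$ and put $u=x_I$. Let $P_u$ be the set of strings of $P$ that have a fragment within edit distance $K$ of $u$.

Suppose $|P_u|\ge N/(2B)$. Then some sample lies in $P_u$, except with probability $\exp(-\ell)$. This gives $\delta(u)\le K$, and so $\delta(q_I)\le K+k$.

Suppose instead $|P_u|<N/(2B)$, and fix $t$. By (3), the expected number of strings outside $P_u$ that have the key $(t,h_t(u))$ is at most $2^{-k}N/(4B)$. By Markov's inequality, this key fails to be light with probability at most $2^{-k-1}$. It is a key of $q$ with probability at least $2^{-k}$. So it is both shared and light with probability at least $2^{-k-1}$. All $L$ independent trials fail with probability at most $\exp(-\ell)$.

There are at most $A^2$ common intervals, and a union bound finishes the proof. ∎

**Lemma 5 (atoms).** Suppose $q$ and $x$ share no light key. Then $\delta(q_I)\le e(I)$ for every atom $I$ with $e(I)\ge1$.

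*Proof.* Each of the points $1,\dots,d-1$ is the midpoint of exactly one dyadic interval. So the interior common cuts are the midpoints of those dyadic intervals of length at least 2 that are active for both $q$ and $x$. This family is closed under taking parents. Hence each atom is a dyadic interval that has length 1, or is quiet for $q$, or is quiet for $x$. Also, all common cuts are popular, because no light key of type 1 is shared.

If $|I|=1$, then $\delta(q_I)\le1\le e(I)$.

If $I$ is quiet for $q$, then $q_I$ is a substring of $z$ with endpoints within $R$ of those of $I$. So $q_I\in D$.

If $I=[a,b)$ is quiet for $x$, note that $[\sigma(a),\sigma(b))\subseteq I^+$. Thus $x_I$ is a substring of $z$ with endpoints within $R+r$ of $a$ and $b$. So $x_I\in D$ and $\delta(q_I)\le e(I)$. ∎

**Lemma 6 (merging).** Suppose $q$ and $x$ share no light key. Let $I$ be a common interval with $e(I)\ge1$, split into consecutive intervals $I_1$ and $I_2$. Then
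$$\delta(q_I)\le\delta(q_{I_1})+\delta(q_{I_2})+2\kappa\,e(I).$$

*Proof.* Put $s=e(I)$, $v=q_I$ and $u=x_I$. Let $w$ be the query's minimizer of $\mathrm{score}_s(\cdot,v)$.

By (1), some word of $U$ is within $\delta(q_{I_1})+\delta(q_{I_2})$ of $v$. Comparing its score with that of $w$, and using (4), we get
$$\partial(w,v)\le\delta(q_{I_1})+\delta(q_{I_2})+2s(\kappa-1).$$

Replacing $v$ by $u$ changes every score by at most $s$, so $w\in W_s(u)$. If $\partial(w,u)<\delta(u)$, then $w$ would be a shared key of type 3, and all such keys are light. Therefore $\delta(u)\le\partial(w,u)$, and
$$\delta(v)\le\delta(u)+s\le\partial(w,u)+s\le\partial(w,v)+2s .$$
Combining the two displayed inequalities proves the lemma. ∎

**Lemma 7.** Suppose $q$ and $x$ share no light key and the conclusion of Lemma 4 holds. Then
$$\delta(q)=O\Big(\frac r\gamma\,\log\Big(2+\frac r{k+1}\Big)\Big).$$

*Proof.* Scan the atoms from left to right, collecting them into a *run* as long as its weight stays at most $k$. An atom that would push the weight above $k$ becomes a *separator*, and a new run starts after it.

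A separator has weight at least 1. Together with the preceding run, which may be empty, it has weight at least $k+1$. So there are at most $g=\lfloor r/(k+1)\rfloor$ separators and at most $g+1$ runs.

Discard the empty runs. The remaining pieces partition $[0,d)$, and of any two consecutive pieces at least one is a separator. By Lemmas 4 and 5, the sum of $\delta(q_I)$ over the pieces is at most $(g+1)(K+k)+r$.

Merge the pieces along a balanced binary tree. Each internal vertex is a common interval of weight at least 1, so Lemma 6 applies to it. The intervals at any one depth are disjoint, so their weights sum to at most $r$. Hence
$$\delta(q)\le(g+1)(K+k)+r+2\kappa r\lceil\log(2g+1)\rceil .$$
If $k=0$, the first term vanishes. Otherwise $g+1\le2r/k$ and $K+k=O(k/\gamma)$, so the first term is $O(r/\gamma)$. Finally, $\kappa=O(1/\gamma)$. ∎

Now follow a path from the root. Whenever $q$ and $x$ share a light key, move to the child of the first such key. Every node on this path contains $x$ and is visited by the query.

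The node reached at a given depth is determined by the randomness of smaller depths. So Lemma 4 applies to it conditionally. The path has at most $n$ nodes, so the conclusion of Lemma 4 holds along the whole path with probability at least $0.95$.

If the path ends at a leaf, then $x$ is a candidate. Otherwise Lemma 7 and (2) apply at its last node. Including the conditioning in Section 4.1, with probability at least $0.85$ the approximation is
$$O\big(\gamma^{-1}\log(2+r/(k+1))\big).\tag{5}$$

### 4.4 Time and space

Node sizes drop by a factor of at least $B$ per level, and internal nodes hold more than $B$ strings. So the depth is at most $\tau=\lfloor\log_Bn\rfloor$.

By (4), the children of a node of size $N$ have total size at most
$$N(A+AL+4ArG^2)\le N\,A^{O(1)}B^{2\gamma}.$$
Hence the nodes of all the buckets have total size $O(A^{O(\tau)}n^{1+2\gamma})$. The query has at most $A+AL+Ar\le A^{O(1)}2^k$ keys at each node.

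All words have length $O(d)$, so one evaluation of $\partial$ costs $O(dR)$. By brute force, a node of size $N$ is built in time $NdB^{O(1)}$. A visit costs $dB^{O(1)}$, including binary searches among the keys.

A node needs only $NB^{O(1)}$ words of storage. Each dictionary word is stored as a pointer to a substring or as a pair of earlier words, and is expanded during a visit. Each key of type 2 is stored as an index $t$ and a pointer to a fragment, and is recomputed when compared. The hash functions take $dB^{O(1)}$ words in total. Altogether:

- the query time is $d\,B^{O(1)}\big(A^{O(1)}2^k\big)^\tau$;
- the space is $O(dn)+dB^{O(1)}+A^{O(\tau)}B^{O(1)}n^{1+2\gamma}$;
- the preprocessing time is $d\,A^{O(\tau)}B^{O(1)}n^{1+2\gamma}$.

**Part (a).** Let $\gamma$ be a sufficiently small absolute constant times $\varepsilon$. Put $B=A\lceil n^\gamma\rceil$ and $k=\lceil\gamma\log B\rceil$. Then
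$$\tau\le1/\gamma,\qquad 2^{k\tau}\le2^\tau n^\gamma,\qquad k\ge\gamma^2\log n .$$
If $k\le r$, the claim follows from (5) and the bounds above. If $r<k$, then $3^r\le B^{2\gamma}$, and Theorem 3 with approximation $1/\gamma$ gives the claim.

**Part (b).** Take $k=0$, $\gamma=\varepsilon/2$ and $B=A\cdot2^{\lceil\sqrt{\log n\log A}\,\rceil}$. Then $\tau\log A\le\sqrt{\log n\log A}$, and the claim follows from (5) and the same bounds. ∎

## 5. Proof of Theorem 2

The factor $A^{O(\tau)}$ above comes from following every key. We now give the keys weights and sample among them.

Let $\gamma\le1/4$ be a sufficiently small absolute constant times $\varepsilon$, and put $B=d\lceil n^\gamma\rceil$. We again build a tree. Its root holds $S$, and nodes with at most $B$ strings are leaves.

At a node holding a set $P$ of $N>B$ strings, take $\partial=\mathrm{ED}$ and let $F(y)$ consist of all nonempty substrings of $y$. Initialize $D$ with the empty word and the at most $dB$ letters that occur in more than $N/B$ strings. Saturate it by Lemma 2 and store the strings $y_w$. Then $M=|U|\le B^{O(1)}$.

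**Gains.** For $m\in\{1,2,4,\dots,2d\}$ and $i\in\mathbb Z$, let $y_{i,m}$ be the substring of $y$ on $[i,i+m)\cap[0,d)$. There are $J=\log d+2$ scales $m$. Define $g_1(u)=\delta(u)$, and for $m\ge2$ define
$$g_m(u)=g(u)=\delta(u)-\min_{w\in U}\mathrm{ED}(w,u).$$
Since $D\subseteq U$, we have $0\le g_m(u)\le|u|$. The function $g$ is 2-Lipschitz. Put
$$V(y)=\sum_m\frac1m\sum_ig_m(y_{i,m}),\qquad \Phi_m(y)=\frac1m\sum_i\delta(y_{i,m}).$$
By (1), for $m\ge2$,
$$\delta(y_{i,m})\le\delta(y_{i,m/2})+\delta(y_{i+m/2,m/2})+g(y_{i,m}).$$
Summing over $i$ gives $\Phi_m(y)\le\Phi_{m/2}(y)+\frac1m\sum_ig(y_{i,m})$. At scale $2d$, there are $d+1$ windows equal to $y$. Telescoping yields
$$V(y)\ge\Phi_{2d}(y)\ge\delta(y)/2.\tag{6}$$

**Weights.** The keys are the letters and, separately, the entries of $U$. Put $H=(4M)^2$. For an integer $s\ge1$, let $\pi_{s,u}$ be the probability distribution on $U$ proportional to $H^{-\mathrm{ED}(w,u)/s}$.

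For a letter $u$, let $\nu_{1,u}$ put weight $\delta(u)$ on the key $u$. For the empty word it is zero. For $m\ge2$ let
$$\nu_{m,u}(w)=\mathbf 1[\mathrm{ED}(w,u)<\delta(u)]\ \sum_{s=1}^{g(u)}\pi_{s,u}(w).$$
Define
$$\mu_y=\sum_m\frac1m\sum_i\nu_{m,y_{i,m}} .$$
Its total weight is at most $V(y)$. By the initialization and by saturation, each key has positive weight for at most $N/B$ strings of $P$.

Write $\mathrm{ov}(\mu,\mu')=\sum_a\min(\mu(a),\mu'(a))$ for the overlap of two weight vectors. Put $\omega=H^{-2\gamma}/2$.

**Lemma 8.** If $\mathrm{ED}(q,x)\le r$ and $\delta(q)\ge28Jr/\gamma$, then
$$\frac{\mathrm{ov}(\mu_q,\mu_x)}{\sum_a\max(\mu_q(a),\mu_x(a))}\ge\frac\omega4 .$$

*Proof.* First consider two words $u,v$ at distance $e$. Let $s\ge1$ be an integer with $e/\gamma\le s\le\min(g(u),g(v))$. Then $\pi_{s,v}\ge H^{-2\gamma}\pi_{s,u}$ pointwise, so these two distributions have overlap at least $2\omega$.

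A word $w$ with $\mathrm{ED}(w,u)\ge\delta(u)$ is at least $g(u)\ge s$ farther from $u$ than the best word of $U$. Hence $\pi_{s,u}(w)\le1/H$, and likewise for $v$. The two indicators therefore remove at most $2M/H=1/(8M)\le\omega$ of the overlap.

The number of admissible $s$ is at least $\min(g(u),g(v))-e/\gamma$. Overlap is superadditive and $g$ is 2-Lipschitz, so for $m\ge2$,
$$\mathrm{ov}(\nu_{m,u},\nu_{m,v})\ge\omega\big(\max(g_m(u),g_m(v))-(2+1/\gamma)e\big).\tag{7}$$
This also holds for $m=1$ when $u=v$.

An optimal alignment gives an order-preserving matching $i\mapsto\sigma(i)$ between equal letters of $q$ and $x$, with at most $r$ unmatched positions in each string. Extend both strings to $\mathbb Z$ by blanks, and match each position outside $[0,d)$ to itself.

Fix $m$. For a matched $i$, let $a_i$ count the unmatched positions of $q$ in $[i,i+m)$. Let $b_i$ count those of $x$ in $[\sigma(i),\sigma(i)+m)$. The two extended windows have a common subsequence of length $m-\max(a_i,b_i)$. Erasing blanks does not increase edit distance, so
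$$\mathrm{ED}(q_{i,m},x_{\sigma(i),m})\le2(a_i+b_i).$$
Each unmatched position lies in $m$ windows, so these distances sum to at most $4rm$. For $m=1$, the paired windows are equal. Windows that start at unmatched positions contribute at most $r$ per scale to each of $V(q)$ and $V(x)$.

Let $V=\max(V(q),V(x))$. Summing (7) over all paired windows, with weights $1/m$, gives
$$\mathrm{ov}(\mu_q,\mu_x)\ge\omega\big(V-Jr(9+4/\gamma)\big)\ge\omega(V-7Jr/\gamma).$$
By (6), $V\ge14Jr/\gamma$, so the overlap is at least $\omega V/2$. The denominator in the lemma is at most $2V$. ∎

**Sampling.** Keep only the keys that have positive weight for some string of $P$. For $x\in P$, this cannot decrease the ratio in Lemma 8.

Give each key $a$ an independent exponential variable $E_a$ of mean 1. Hash $y$ to the key minimizing $E_a/\mu_y(a)$, and skip strings with $\mu_y=0$. Two weight vectors $\mu,\mu'$ that are both positive at $a$ both select $a$ with probability
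$$\Big(\sum_b\max\Big\{\frac{\mu(b)}{\mu(a)},\frac{\mu'(b)}{\mu'(a)}\Big\}\Big)^{-1}\ \ge\ \frac{\min(\mu(a),\mu'(a))}{\sum_b\max(\mu(b),\mu'(b))}.$$
So under the hypothesis of Lemma 8, $q$ and $x$ collide with probability at least $\omega/4$.

Draw $L=\lceil(4/\omega)\ln(10/\gamma)\rceil$ such hashes independently at the node. Create a child for each nonempty bucket of each hash. Every child holds at most $N/B$ strings, so the depth $\tau$ is at most $\log_Bn\le1/\gamma$. The query records the dictionary candidate and visits its at most $L$ buckets. It scans the leaves it reaches and returns the closest string seen.

**Analysis.** Consider a visited internal node that contains a string $x$ with $\mathrm{ED}(q,x)\le r$. If $\delta(q)<28Jr/\gamma$, then by (2) the dictionary candidate is within distance $O(\gamma^{-1}r\log d)$ of $q$. Otherwise the query visits a child containing $x$, except with probability $\gamma/10$. Along one path, the total failure probability is at most $1/10$.

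Since $L=O_\gamma(B^{O(\gamma)})$, we have $L^\tau=O_\gamma(n^{O(\gamma)})$. So the query visits $O_\gamma(n^{O(\gamma)})$ nodes, and the nodes have total size $O_\gamma(n^{1+O(\gamma)})$. A visit costs $O_\gamma(B^{O(1)})$. A node of size $N$ takes $O_\gamma(NB^{O(1)})$ time and space to build. As $B^{O(1)}=d^{O(1)}n^{O(\gamma)}$, Theorem 2 follows. ∎

## References

- [AN25] A. Andoni, N. Shekel Nosatzki. Embeddings into similarity measures for nearest neighbor search. FOCS 2025, 864–893.
- [AR15] A. Andoni, I. Razenshteyn. Optimal data-dependent hashing for approximate near neighbors. STOC 2015.
- [B97] A. Broder. On the resemblance and containment of documents. Compression and Complexity of Sequences, 1997.
- [CGK16] D. Chakraborty, E. Goldenberg, M. Koucký. Streaming algorithms for embedding and computing edit distance in the low distance regime. STOC 2016.
- [CGL04] R. Cole, L.-A. Gottlieb, M. Lewenstein. Dictionary matching and indexing with errors and don't cares. STOC 2004.
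- [I04] P. Indyk. Approximate nearest neighbor under edit distance via product metrics. SODA 2004.
- [IM98] P. Indyk, R. Motwani. Approximate nearest neighbors: towards removing the curse of dimensionality. STOC 1998.
- [M21] S. McCauley. Approximate similarity search under edit distance using locality-sensitive hashing. ICDT 2021; arXiv:1907.01600.
- [M24] S. McCauley. Improved space-efficient approximate nearest neighbor search using function inversion. arXiv:2407.02468.
- [MJ18] R. Moulton, Y. Jiang. Maximally consistent sampling and the Jaccard index of probability distributions. ICDM 2018.
- [MPX13] G. Miller, R. Peng, S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.
- [MT07] F. McSherry, K. Talwar. Mechanism design via differential privacy. FOCS 2007.
- [OR07] R. Ostrovsky, Y. Rabani. Low distortion embeddings for edit distance. J. ACM 54(5), 2007.
- [U85] E. Ukkonen. Algorithms for approximate string matching. Information and Control 64, 1985.
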